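\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,tikz}
\newcommand{\bb}{\mathbb}
\newcommand{\eps}{\varepsilon}
\newtheorem{lemma}{Lemma}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}

\title{An Aperiodic Convex Tile in Dimension Four and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A convex polygon that tiles the plane also tiles it periodically, with at most three orbits of tiles. We show that both conclusions fail in every dimension $d\ge 4$. We construct a convex polytope, with $15$ facets when $d=4$, whose congruent copies tile the space but never periodically. Mirror images are allowed, and the tilings are not assumed to be face-to-face. The same construction gives convex polytopes that tile periodically but need arbitrarily many orbits of tiles.
\end{abstract}

\section{Introduction}

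The second part of Hilbert's 18th problem asks how much symmetry a tiling by congruent polyhedra can be expected to have \cite{gs}. For convex tiles in the plane, the answer comes from a classification. Reinhardt \cite{reinhardt} listed three types of hexagons, and Zhu, Wang and Yan \cite{zwy} recently completed the proof that there are no others. Rao \cite{rao} showed by computer that the fifteen known types of pentagons are all the types. Each type has a periodic tiling with at most three orbits of tiles. In particular, no convex polygon is aperiodic.

Without convexity, the picture is very different. There are aperiodic tiles in the plane \cite{smkg} and in three dimensions \cite{tsiokos}. There are aperiodic translational tiles in high dimensions \cite{gt}, and now also in dimension three \cite{openai}. Socolar \cite{socolar} found three dimensional tiles that tile periodically but need arbitrarily many orbits. None of these tiles is convex. For translations this is unavoidable, because Venkov \cite{venkov} and McMullen \cite{mcmullen} proved that a convex body that tiles by translations also tiles by a lattice.

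This paper asks whether convexity still guarantees a periodic tiling in higher dimensions, when all congruent copies may be used. The closest earlier work is the biprism of Schmitt, Conway and Danzer \cite{danzer,bf}. This convex polyhedron forms corrugated layers, and each layer is twisted by a fixed angle relative to the one below. The biprism is aperiodic provided mirror images are forbidden. If they are permitted, then a mirrored layer undoes the twist, and a periodic tiling appears. We know of no published convex tile, in any Euclidean dimension, that is aperiodic when mirror images are permitted.

Throughout the paper, a {\em tiling} by $P$ is a covering of ${\bb R}^d$ by images of $P$ under arbitrary isometries, with disjoint interiors. It is {\em periodic} if it is invariant under a lattice of translations of rank $d$. Two tiles have the same {\em orientation} if they are translates of each other. The {\em orbits} of a tiling are the orbits of its symmetry group on the tiles.

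Next, we describe the tile. Fix $d\ge 4$. The index $i$ always runs over $1,\dots,d-4$, so that everything carrying this index may be ignored when $d=4$. Let $0<b<a$ be small. Choose a basis of unit vectors $E,U,X,Y,W_i$ of ${\bb R}^d$, such that
\[
U\cdot X=U\cdot Y=a,\qquad X\cdot Y=b,
\]
and all other pairs are orthogonal. Let $z,u,x,y,w_i$ be the inner products of a point with these vectors. Put $\sigma_i=10^i$, and $f(s)=\max(0,|s|-1)$ for $|s|\le 2$. For small $\eps>0$, the tile $P=P(a,b,\eps)$ is given by
\begin{gather*}
|u|\le 1,\quad |x|\le 2,\quad |y|\le 2,\quad |w_i|\le 1, \\
-1+\eps\Bigl(f(y)+\sum\sigma_i|w_i|\Bigr)\le z\le 1+\eps\Bigl(1-|u|-f(x)-\sum\sigma_i|w_i|\Bigr).
\end{gather*}
It is a convex polytope with $9\cdot 2^{d-4}+2(d-1)$ facets. For $d=4$, it is a slightly skewed box, with the top creased into six facets and the bottom creased into three.

\bigskip

\noindent {\bf Main Theorem.}
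For every $d\ge 4$, there is a convex polytope $P(a,b,\eps)$ that tiles ${\bb R}^d$, such that every tiling by it has tiles in infinitely many orientations. In particular, no tiling is periodic, and no tiling has finitely many orbits.

\bigskip

Other values of the parameters give tiles that do have periodic tilings, but only complicated ones.

\begin{theorem*}
For every $d\ge 4$, there are $t_0,C>0$ with the following property. Let $0<t<t_0$, let
\[
a=\frac{2t}{1+t^2},\qquad b=\frac{2t^2}{1+t^2},
\]
and let $\eps$ be sufficiently small in terms of $d$ and $t$. Then $P(a,b,\eps)$ tiles ${\bb R}^d$, and it has a periodic tiling if and only if $t$ is rational. Every tiling by it has at least $Ct^{-1/2}$ orbits.
\end{theorem*}

Taking $t=\frac{1}{n}$, we get convex $4$-polytopes with $15$ facets, for which the least number of orbits is finite but arbitrarily large. So in dimension four there can be no finite list of types, each with its own periodic pattern, like the lists for hexagons and pentagons.

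The idea of twisted corrugated layers is due to Schmitt, Conway and Danzer. What is new is a corrugation that makes consecutive layers share two directions instead of one, and that prevents a layer from being followed by its own inverse. The directions of successive layers then trace a path on a sphere. Mirror images let the path turn left or right, but never let it step back.

In Section \ref{technical}, we determine what can lie on top of a tile in an arbitrary tiling. Section \ref{proof} constructs the tilings and proves the two theorems. Section \ref{comment} explains what the theorems leave open, including dimension three.

\section{Technical Preparation}
\label{technical}

We assume that $a$ is small in terms of $d$, and then that $\eps<a$ is small in terms of $d,a,b$. The constants in $O(\cdot)$ depend only on $d$. In particular, $P$ contains a ball of radius $\frac12$ and has diameter $O(1)$, and all tilings by $P$ are locally finite.

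For each tile in a tiling, we fix an isometry from $P$ onto it. In a periodic tiling, we do this compatibly with the translations. Every tile then has its own {\em frame} $E,U,X,Y,W_i$ and its own coordinates. We may replace $(U,X,Y)$ by $(-U,-X,-Y)$, or $W_i$ by $-W_i$, because these are symmetries of $P$.

The facets with outer normals $\pm U,\pm X,\pm Y,\pm W_i$ are the {\em walls}. The other facets are the {\em caps}. A top cap has outer normal $E+\eps m$, and a bottom cap has outer normal $-E+\eps m$, where
\[
m=\alpha U+\beta X+\sum s_i\sigma_iW_i\quad\text{(top)},\qquad
m=\beta Y+\sum s_i\sigma_iW_i\quad\text{(bottom)}.
\]
Here $\alpha,s_i\in\{\pm1\}$ and $\beta\in\{0,\pm1\}$. Every cap is a parallelepiped. Two kinds of caps, and some of their edges, need names.
\begin{itemize}
\item A {\em roof} is a top cap with $\beta=0$. It lies over $0\le\alpha u\le 1$, $|x|\le 1$, $|y|\le 2$, $0\le s_iw_i\le 1$. Its two {\em crests} are the edges $u=0$, $x=\pm1$, $w_i=0$.
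\item A {\em ramp} is a bottom cap with $\beta\ne 0$. It lies over $|u|\le 1$, $|x|\le 2$, $1\le\beta y\le 2$, $0\le s_iw_i\le 1$. Its two {\em feet} are the edges $u=\pm1$, $\beta y=2$, $s_iw_i=1$.
\end{itemize}
Let $D$ be the vector with $Y\cdot D=1$ that is orthogonal to $E,U,X,W_i$. Then $|D|=1+O(a)$. Crests are parallel to $D$ and have length $4|D|$. Exchanging $X$ and $Y$ is an isometry of ${\bb R}^d$, so feet have the same length.

A {\em ridge} is a face of codimension two. A ridge between two caps is a {\em fold}. If the caps have vectors $m$ and $m'$, then the dihedral angle at the fold is $\pi-\theta$, where
\[
0<\theta=\eps|m-m'|+O(\eps^2).
\]
Along the relative interior of a crest, all the ridges that bound the roof are folds.

The dihedral angle between two walls has cosine $\pm a$, $\pm b$ or $0$. For a ridge between a cap and a wall with outer unit normal $N$, we call $\omega=N\cdot m$ the {\em weight}. The dihedral angle is
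\begin{equation}\label{angle}
\frac{\pi}{2}+\arcsin\frac{\eps\omega}{\sqrt{1+\eps^2|m|^2}}
=\frac{\pi}{2}+\eps\omega+\eps^3\Bigl(\frac{\omega^3}{6}-\frac{\omega|m|^2}{2}\Bigr)+O(\eps^5).
\end{equation}
A right angle between two walls is given weight $0$. With $S=\sum\sigma_i^2$, the weights are as follows.

\begin{center}
\begin{tabular}{|l|c|c|}
\hline
ridge & $\omega$ & $|m|^2$ \\
\hline
$U$-wall and roof & $1$ & $1+S$ \\
$Y$-wall and ramp & $1$ & $1+S$ \\
$U$-wall or $X$-wall, and top cap with $\beta\ne0$ & $1+\alpha\beta a$ & $2+2\alpha\beta a+S$ \\
$W_i$-wall and any cap & $\sigma_i$ & \\
any other wall and cap & $|\omega|\le a+b$ & \\
\hline
\end{tabular}
\end{center}

\begin{lemma}\label{fold}
In any tiling, almost every point of a fold lies in exactly two other tiles. It lies on a ridge of each, with dihedral angle $\frac{\pi}{2}+O(\eps)$. If the fold is the fold $u=0$ between two roofs, then both ridges have weight $1$. If it is a fold $w_i=0$, then both have weight $\sigma_i$.
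\end{lemma}

\begin{proof}
Near almost every point of the fold, each tile containing the point is the product of the affine span of the fold with a plane sector. The angles of the sectors sum to $2\pi$, so the other tiles contribute $\pi+\theta$.

If one of them had a facet or a fold at the point, then a positive angle $O(\eps)$ would remain, and no sector is that small. Hence all their angles are $\frac{\pi}{2}+O(a)$, and there are exactly two. Suppose one of the two has cosine $\pm a$ or $\pm b$. Since $\eps$ is small compared with $b$ and $a-b$, the other must be its supplement. This contradicts $\theta>0$. Therefore both ridges have weights, say $\omega_1$ and $\omega_2$. There are only finitely many weights, so \eqref{angle} gives, for small $\eps$,
\[
\omega_1+\omega_2=|m-m'|.
\]

For a fold $w_i=0$, the right side is $2\sigma_i$. By the table, $\omega_1=\omega_2=\sigma_i$.

For the fold between two roofs along $u=0$, the right side is $2$. The pair of weights is then $(1,1)$ or $(1+a,1-a)$. Here
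\[
\theta=2\arcsin\frac{\eps}{\sqrt{1+\eps^2(1+S)}}=2\eps-\bigl(\tfrac23+S\bigr)\eps^3+O(\eps^5).
\]
By \eqref{angle}, the second pair would give
\[
\theta=2\eps-\bigl(\tfrac53+a^2+S\bigr)\eps^3+O(\eps^5).
\]
This is impossible for small $\eps$.
\end{proof}

A consequence of Lemma \ref{fold} is that the relative interior of a facet never contains an open piece of a fold of another tile.

We define the {\em size} of a cone in a hyperplane to be the fraction of the unit ball of that hyperplane that it occupies.

\begin{lemma}\label{cone}
At any point of a facet that is not a vertex, the tangent cone of the facet has size at least $2^{2-d}-O(a)$. At a point in the relative interior of a crest, the tangent cone of the roof has size $2^{2-d}+O(a)$.
\end{lemma}

\begin{proof}
In the hyperplane of a facet, there is an orthonormal basis, such that the outer normal of each ridge is within $O(a)$ of a basis vector or its negative. Two ridges with nearly opposite normals are disjoint. At a point that is not a vertex, the normals of the ridges through the point do not span the hyperplane. They are therefore close to at most $d-2$ of the $d-1$ axes, with one sign for each axis. The tangent cone differs by a set of size $O(a)$ from the corresponding orthant. On a crest, exactly $d-2$ axes occur.
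\end{proof}

The next lemma is the key to both theorems.

\begin{lemma}\label{stand}
In any tiling, let $F$ be a roof of a tile $T$. Let $p$ be a point in the relative interior of a crest of $F$, such that $p$ is not a vertex of any tile. Then there is another tile $T'$ with a facet $F'$ that coincides with $F$ near $p$. The facet $F'$ is a ramp, and $p$ lies on a foot of $F'$. The signs in the frame of $T'$ can be chosen so that
\[
E'=E,\qquad U'=X,\qquad Y'=U,\qquad W_i'=W_i.
\]
Moreover, the $U$-walls of $T'$ lie in the hyperplanes $x=\pm1$, and the $Y$-wall and the $W_i$-walls adjacent to $F'$ lie in the hyperplanes $u=0$ and $w_i=0$.
\end{lemma}

In this situation, we say that $T'$ {\em stands on} $F$, or on $T$.

\begin{proof}
Let $\alpha,s_i$ be the signs of $F$, and let the crest $\ell$ be $u=0$, $x=\eta$, $w_i=0$, where $\eta=\pm1$. Let $K$ be the tangent cone of $F$ at $p$. The facet $F$ is covered by facets of other tiles that lie in the same hyperplane and have disjoint relative interiors. Consider those whose tangent cones at $p$ overlap the interior of $K$. Near $p$, the boundary of $F$ consists of folds, so none of these facets can cross it. Their tangent cones therefore lie in $K$ and cover $K$. By Lemma \ref{cone}, there is room for only one. This gives $T'$ and $F'$.

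The point $p$ lies in the relative interior of an edge $\ell'$ of $F'$, on the same line as $\ell$. Let $G_u,G_x,G_i$ be the facets of $T'$ that meet $F'$ along the folds $u=0$, $x=\eta$, $w_i=0$ of $T$. Let $N_u,N_x,N_i$ be their outer unit normals. By Lemma \ref{fold}, each of these facets meets $F'$ at an angle $\frac{\pi}{2}+O(\eps)$. Hence $N_u,N_x,N_i$ are within $O(\eps)$ of $-\alpha U$, $\eta X$, $-s_iW_i$, and
\[
N_u\cdot N_x=-\alpha\eta a+O(\eps).
\]
The inner product of the unit normals of a cap and a wall is $O(\eps)$. For two caps, it is $\pm1+O(\eps)$. Therefore $G_u$ and $G_x$ are walls, one of them is a $U$-wall, and $N_u\cdot N_x=-\alpha\eta a$ exactly.

By Lemma \ref{fold}, the ridge $F'\cap G_i$ has weight $\sigma_i$ and the ridge $F'\cap G_u$ has weight $1$. So $F'$ is a cap, $G_i$ is a $W_i$-wall, and the table leaves two cases.

In the first case, $F'$ is a roof and $G_u$ is a $U$-wall. A roof does not meet the $X$-walls, so $G_x$ is a $Y$-wall. Then $\ell'$ is given by $|x'|\le1$ on its line. It has length $2|D|$, and both of its ends lie on folds of $T'$. Since $\ell$ has length $4|D|$, some end $q$ of $\ell'$ is in the relative interior of $\ell$. By convexity, we have $F'\subset p+K$. Near $q$, the facet $F$ coincides with $p+K$. The fold of $T'$ that bounds $F'$ at $q$ and is transverse to $\ell'$ therefore enters the relative interior of $F$. This contradicts Lemma \ref{fold}.

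So we are in the second case: $F'$ is a ramp, $G_u$ is a $Y$-wall, $G_x$ is a $U$-wall, and $\ell'$ is a foot. The outer normals of $F$ and $F'$ are
\[
n=E+\eps\Bigl(\alpha U+\sum s_i\sigma_iW_i\Bigr),\qquad
n'=-E'+\eps\Bigl(N_u+\sum\sigma_iN_i\Bigr).
\]
They have the same length, so $n'=-n$. This implies
\[
N_u\cdot n=-\eps,\qquad N_x\cdot n=\alpha\eta a\eps,\qquad N_i\cdot n=-\sigma_i\eps.
\]
The unit vectors $-\alpha U$, $\eta X$, $-s_iW_i$ have these same inner products with $n$. They are also orthogonal to the same folds, and point out of $F$ across them. These properties determine a unit vector, so
\[
N_u=-\alpha U,\qquad N_x=\eta X,\qquad N_i=-s_iW_i.
\]
Then $n'=-n$ gives $E'=E$. We also get $U'=\pm X$ and $Y'=\pm U$, and the two signs agree because $U'\cdot Y'=a=X\cdot U$. Finally, the two $U$-walls of $T'$ are at distance $2$ from each other, so they lie in $x=\eta$ and $x=-\eta$.
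\end{proof}

Let $V$ be the three dimensional space spanned by $U,X,Y$. A {\em chain} is a sequence of unit vectors $\xi_j\in V$ satisfying
\[
(\xi_{-1},\xi_0,\xi_1)=(Y,U,X),\qquad \xi_j\cdot\xi_{j+1}=a,\qquad \xi_j\cdot\xi_{j+2}=b.
\]
The index runs over $j\ge -1$, or over all integers. We also introduce the positive numbers
\[
\lambda=\frac{a-b}{1-a},\qquad \mu=\frac{a+b}{1+a}.
\]

\begin{lemma}\label{chain}
The chains are exactly the sequences with the given initial vectors that satisfy
\begin{equation}\label{rec}
\xi_{j+2}=\kappa_j\xi_{j-1}+\nu_j(\xi_{j+1}-\kappa_j\xi_j),
\end{equation}
where each $(\kappa_j,\nu_j)$ is $(1,\lambda)$ or $(-1,\mu)$. Every tile $T_0$ in a tiling is the start of a sequence of tiles $T_0,T_1,T_2,\dots$, such that $T_j$ has $(Y,U,X)=(\xi_{j-1},\xi_j,\xi_{j+1})$ for a chain $\xi_j$.
\end{lemma}

\begin{proof}
At most two unit vectors in $V$ have prescribed inner products with $\xi_j$ and $\xi_{j+1}$. For $\kappa=\pm1$, reflect $\kappa\xi_{j-1}$ in the plane orthogonal to $\xi_{j+1}-\kappa\xi_j$. The result is the right side of \eqref{rec}. It is a unit vector, with inner products $b$ and $a$ with $\xi_j$ and $\xi_{j+1}$. The two results lie on opposite sides of the plane of $\xi_j,\xi_{j+1}$, so they are the two possibilities.

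For the second claim, let $T_{j+1}$ be a tile standing on $T_j$. In Lemma \ref{stand}, the remaining vector $X'$ is orthogonal to $E$ and to all $W_i$, and therefore lies in $V$.
\end{proof}

The last lemma is only needed for the second theorem.

\begin{lemma}\label{row}
In a periodic tiling, if $T$ is a tile, then $T+4D$ is also a tile. Here $D$ is taken in the frame of $T$.
\end{lemma}

\begin{proof}
Count each crest once for every roof that contains it. Then each tile has $2^{d-2}$ crests and $2^{d-2}$ feet, all of the same length. Lemma \ref{stand} matches almost every point of every crest with a point of a foot. The matching is injective, preserves length, and commutes with the translations of the tiling. Modulo these translations, the crests and the feet have the same finite total length. Hence almost every point of every foot is matched.

Fix a roof $F$ of $T$. Let $\ell_\pm$ be its crests, and let $q_\pm$ be their ends in the wall $y=2$. Let $T_\pm$ be the tile standing on $F$ whose foot covers a segment of $\ell_\pm$ ending at $q_\pm$. We claim that one of these two feet continues past $q_\pm$.

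Suppose neither does. By Lemma \ref{stand}, the ramp of $T_+$ has its other foot on the line of $\ell_-$. The walls at the ends of the feet and of the crests are within an angle $O(a)$ of being orthogonal to $D$. So this other foot ends within $O(a)$ of $q_-$. It overlaps the foot of $T_-$, and the two ramps overlap. Therefore $T_+=T_-$, and $q_+,q_-$ lie in one $X$-wall of this tile. The vector $q_+-q_-$ has inner products $0,0,2$ with $Y,U,X$. By \eqref{rec}, its inner product with the normal $X'$ of the wall is $2\lambda$ or $2\mu$. This is not zero, a contradiction.

So some tile $T'$ standing on $F$ has a foot that continues past an end $q$ of a crest. The part of the foot just beyond $q$ is matched with a crest of another tile $\tilde T$, and $\tilde T$ contains $q$. The ramp of $T'$ lies on roofs of both $T$ and $\tilde T$. By Lemma \ref{stand}, the two tiles have the same coordinates $u,x,w_i,z$, after a choice of signs. Their upper halves $z\ge0$ are therefore two segments of one infinite prism in the direction $D$, and their facing $Y$-walls meet at $q$.

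Suppose these two walls lie in different hyperplanes. Then they enclose a gap in the prism, which has width $O(a)$ everywhere. The width is positive on the line $u=x=w_i=0$, $z=\frac12$. A point of the gap on this line belongs to a third tile. This tile is convex, contains a ball of radius $\frac12$, and has diameter $O(1)$. So within distance $\frac14$ of the point, it contains a ball whose radius is bounded below in terms of $d$. The ball lies in the prism, and therefore in the gap. This is impossible for small $a$.

Hence the two walls lie in one hyperplane. Then the two tiles have the same $Y$, and $\tilde T=T+4D$.
\end{proof}

\section{Proof of Main Theorem}
\label{proof}

\subsection{The Tilings}

We first show that $P$ tiles the space. Extend $f$ to a function of period $4$ on the line. Then
\[
\begin{array}{lll}
f(s)=0, & f(s+2)=1-|s|, & \text{for }|s|\le 1; \\
f(s)=1-|s-2|, & f(s+2)=0, & \text{for }|s-2|\le 1.
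\end{array}
\]
Figure \ref{profile} shows the role of this function. The region below the graph of $-f$ is cut into convex pieces of one kind. The region above it is cut into convex pieces of two kinds, one flat and one pointed.

\begin{figure}[htp]
\centering
\begin{tikzpicture}[scale=0.9]
\draw[line width=1.2]
	(-2,-0.5) -- (-1,0) -- (1,0) -- (2,-0.5) -- (3,0) -- (5,0) -- (6,-0.5);
\foreach \s in {-2,2,6}
{
\draw (\s,-0.5) -- (\s,-1.4);
\node at (\s,-1.7) {\scriptsize $\s$};
}
\foreach \s in {-1,1,3,5}
{
\draw (\s,0) -- (\s,0.9);
\node at (\s,1.2) {\scriptsize $\s$};
}
\end{tikzpicture}
\caption{The graph of $-f$, and the convex pieces on its two sides.}
\label{profile}
\end{figure}

Let $g$ be the function of period $2$ with $g(s)=|s|$ for $|s|\le1$. Put $A(w)=\sum\sigma_ig(w_i)$, and write $w+j$ for the result of adding $j$ to every $w_i$. Then $A(w+1)=\sum\sigma_i-A(w)$. Consider the {\em layer}
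\[
-1+\eps\bigl(f(y)-f(u)+A(w)\bigr)\le z\le 1+\eps\bigl(f(u+2)-f(x)-A(w)\bigr).
\]
Cut it by the hyperplanes on which $u$ or some $w_i$ is an odd integer, or $x$ or $y$ belongs to $2+4{\bb Z}$. The pieces with $u\in[-1,1]+4{\bb Z}$ are translates of $P$. The pieces with $u\in[1,3]+4{\bb Z}$ are translates of the image of $P$ under the isometry that changes the sign of $z$ and exchanges $x$ and $y$. So the layer is tiled by $P$.

Now take any chain indexed by all the integers, and let $r_j$ be the inner product of a point with $\xi_j$. Put $H=2-\eps\sum\sigma_i$. Let $L_j$ be the congruent layer obtained by substituting
\[
(y,u,x,w,z)\longmapsto(r_{j-1}+2,\;r_j,\;r_{j+1},\;w+j,\;z-jH).
\]
The upper boundary of $L_j$ is
\[
z=jH+1+\eps\bigl(f(r_j+2)-f(r_{j+1})-A(w+j)\bigr).
\]
The lower boundary of $L_{j+1}$ is
\[
z=(j+1)H-1+\eps\bigl(f(r_j+2)-f(r_{j+1})+A(w+j+1)\bigr).
\]
These are the same hypersurface. Therefore the layers $L_j$ fill ${\bb R}^d$, and every chain gives a tiling by $P$.

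\subsection{Generic Parameters}

Choose $a,b$ to be algebraically independent over ${\bb Q}$. We have
\[
a=\frac{\lambda+\mu}{2+\lambda-\mu},\qquad b=a-\lambda(1-a),
\]
so $\lambda,\mu$ are also algebraically independent.

Take any tiling by $P$, and the tiles $T_j$ and the chain $\xi_j$ given by Lemma \ref{chain}. Let $p_j$ be the coefficient of $\xi_1$ in the expression of $\xi_j$ in the basis $\xi_{-1},\xi_0,\xi_1$. Then $p_{-1}=p_0=0$, $p_1=1$, and the $p_j$ satisfy \eqref{rec}. By induction, for $j\ge1$, the number $p_j$ is an integer polynomial in $\lambda,\mu$ of degree exactly $j-1$, with the leading term $\nu_0\nu_1\cdots\nu_{j-2}$. Hence the lines spanned by $\xi_1,\xi_2,\dots$ are distinct. Since $T_j$ has a facet with normal $\xi_j$, the tiles have infinitely many orientations.

A periodic tiling has only finitely many orientations. For the last claim, we use Bieberbach's theorem \cite[Section 3.2]{wolf}: the translations in a discrete group of isometries of ${\bb R}^d$ with compact quotient form a lattice of rank $d$. The index of this lattice is the order of a finite subgroup of $GL_d({\bb Z})$, and is therefore at most a constant $J_d$. The symmetry group of a tiling with finitely many orbits is discrete and has compact quotient. So such a tiling would be periodic. This proves the Main Theorem.

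\subsection{Periodic Tilings}

Now let $a,b$ be arbitrary again. Suppose a tiling has a lattice $\Lambda$ of translations, with $M$ orbits of tiles under $\Lambda$. By Lemma \ref{row}, all of $T,T+4D,\dots,T+4MD$ are tiles, and two of them are in the same orbit. Hence $4nD\in\Lambda$ for some integer $1\le n\le M$.

We apply this to the tiles $T_0,T_1,T_2,T_3$ in Lemma \ref{chain}. The vector $D_j\in V$ of the tile $T_j$ is determined by
\[
\xi_{j-1}\cdot D_j=1,\qquad \xi_j\cdot D_j=\xi_{j+1}\cdot D_j=0.
\]
By \eqref{rec}, the inner products of $D_0,D_1,D_2,D_3$ with $(\xi_1,\xi_2,\xi_3)$ are respectively
\[
(0,\kappa_0,\kappa_0\nu_1),\qquad (0,0,\kappa_1),\qquad (1,0,0),\qquad (\nu_2,1,0).
\]
Therefore
\begin{equation}\label{relation}
D_3-\kappa_0D_0=\nu_2D_2-\kappa_1\nu_1D_1.
\end{equation}
We draw two conclusions.

First, all four $D_j$ lie in the rational span of $\Lambda$, and $D_1,D_2$ are linearly independent. So the coefficients in \eqref{relation} are rational. This means that at least one of $\lambda,\mu$ is rational.

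Second, the right side of \eqref{relation} is a nonzero vector of length $O(a)$. The left side shows that a multiple of it by a positive integer at most $4M^2$ lies in $\Lambda$. Every nonzero vector of $\Lambda$ has length at least $1$, because the tiles contain balls of radius $\frac12$. Hence $M\ge C_1a^{-1/2}$, for a constant $C_1>0$ depending only on $d$. By Bieberbach's theorem, every tiling by $P$ has at least $C_1J_d^{-1}a^{-1/2}$ orbits.

\subsection{The One Parameter Family}

We finish the proof of the second theorem. For $a=\frac{2t}{1+t^2}$ and $b=\frac{2t^2}{1+t^2}$, we have $0<b<a<2t$, and
\[
\lambda=\frac{2t}{1-t},\qquad \mu=\frac{2t}{1+t}.
\]
The bound on the number of orbits follows from the previous subsection. If $t$ is irrational, then both $\lambda$ and $\mu$ are irrational, and there is no periodic tiling.

Suppose $t$ is rational. Take the chain with $\kappa_j=(-1)^j$. Let $R$ be the linear map of $V$ that sends $\xi_{-1},\xi_0,\xi_1$ to $\xi_1,\xi_2,\xi_3$. The two triples have the same inner products, so $R$ is an isometry. The recurrence has period $2$, so $R\xi_j=\xi_{j+2}$ for all $j$. By \eqref{rec}, we have
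\begin{align*}
\xi_2&=\xi_{-1}-\lambda\xi_0+\lambda\xi_1,\\
\xi_3&=\mu\xi_{-1}-(1+\lambda\mu)\xi_0+(\mu+\lambda\mu)\xi_1.
\end{align*}
Therefore $R$ has determinant $-1$ and trace $\mu-\lambda+\lambda\mu=0$. Its eigenvalues are $-1$ and the two primitive sixth roots of unity. Hence $R^6$ is the identity, and $\xi_{j+12}=\xi_j$.

The chain thus consists of finitely many vectors, each a rational combination of $U,X,Y$. The vectors $v\in V$ with $\xi_j\cdot v\in4{\bb Z}$ for all $j$ then form a lattice of rank $3$. The tiling by the layers $L_j$ is invariant under this lattice, under all $2W_i$, and under $12HE$. So it is periodic. This completes the proof.

\section{Comments}
\label{comment}

Our tile is aperiodic in the sense that no tiling has a lattice of periods of full rank. It is not strongly aperiodic, because some tilings have symmetries of infinite order. If all $\kappa_j=1$, then the tiling by the layers $L_j$ has a screw symmetry. It is also invariant under the translation by the vector $v\in V$ with $U\cdot v=X\cdot v=Y\cdot v=4$, since \eqref{rec} then gives $\xi_j\cdot v=4$ for all $j$. We do not know whether a convex polytope in ${\bb R}^4$ can forbid all symmetries of infinite order.

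Dimension three is not settled here. For the biprism, the analogues of the vectors $\xi_j$ lie on a circle, at a fixed angle from each other. The two choices for the next vector are a step forward and a step back, and mirror images make both available. Our tile prescribes $\xi_j\cdot\xi_{j+2}$ in addition to $\xi_j\cdot\xi_{j+1}$, which excludes the step back. This needs three independent directions inside a layer, and so four dimensions in all. Together with the planar classification \cite{rao,zwy}, the Main Theorem leaves $d=3$ as the only dimension in which the existence of a convex aperiodic tile, with mirror images allowed, remains undecided.

\end{document}
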